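\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,xspace,hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\op}[1]{\textsf{#1}}
\newcommand{\Uall}{U^{\mathrm{all}}}
\def\SSVE{{\sc ssve}\xspace}
\def\kVS{{\sc $k$vs}\xspace}
\def\BHP{{\sc bhp}\xspace}
\def\MkU{{\sc m$k$u}\xspace}
\def\LMkU{{\sc local-m$k$u}\xspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Size-Constrained Vertex Cuts via Dense Subhypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
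Size-constrained edge cuts in graphs have logarithmic approximations, while for vertex and hyperedge cuts the known ratios are about $\sqrt n$ or worse. We give a polynomial-time $O(n^{1/4+\eps})$-approximation for Small Set Vertex Expansion, for every set size and with no violation of the size bound. The previous ratio, due to Chlamt\'a\v{c}, Dinitz and Makarychev [SODA 2017], was $\tO(\sqrt n)$ and bicriteria. We also obtain true approximation ratios $O(k^{1/4+\eps})$ for $k$-Vertex Separator, which includes minimum balanced vertex separator, and $O(n^{1/4+\eps})$ for hypergraph partitioning with a fixed number of parts and any fixed positive imbalance. Under the Hypergraph Dense versus Random conjecture, the exponent $1/4$ is optimal for all three problems.

Our strategy resembles the one that Chlamt\'a\v{c}, Dinitz and Krauthgamer [FOCS 2012] introduced for low-degree spanners. We split the instance into local pieces that interact only through a dense-subgraph problem, and solve that problem in a way that is faithful to each piece. Here the pieces are expanders, and the problem joining them is Minimum $k$-Union.

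The technical core is a faithful algorithm for this problem that still attains the log-density threshold. It searches a polynomial-size family of candidate regions, and is analyzed through the regions in which the optimum is most concentrated.
\end{abstract}

\section{Introduction}

Many partitioning problems ask for a cheap cut subject to a bound on the size of one or more sides. When the cut consists of graph edges, R\"acke's trees~\cite{Rac08} give $O(\log n)$-approximations that obey the bound exactly. Much less is known when it consists of vertices or hyperedges. A basic example is {\sc Small Set Vertex Expansion} (\SSVE). Given an $n$-vertex graph and an integer $k$, we seek a set $S$ with $1\le|S|\le k$ that minimizes $|\partial S|/|S|$, where $\partial S$ is the set of vertices outside $S$ with a neighbor in $S$. Louis and Makarychev~\cite{LM14} gave a bicriteria $\tO(n/k)$-approximation. Chlamt\'a\v{c}, Dinitz and Makarychev~\cite{CDM17} gave an $\tO(\sqrt n)$-approximation for all $k$, whose output may have size $(1+\eps)k$. For a bipartite version of the problem they reached the conjecturally optimal exponent $1/4$. We show that the general problem has the same exponent.

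\begin{theorem}\label{thm:ssve}
For every fixed $\eps>0$, \SSVE has a polynomial-time $O(n^{1/4+\eps})$-approximation whose output has size at most $k$.
\end{theorem}

The method also applies to the separators used in divide-and-conquer and in parallel computing. In {\sc $k$-Vertex Separator} (\kVS) we delete as few vertices as possible so that every remaining component has at most $k$ vertices. The choices $k=n/2$ and $k=2n/3$ give the classical balanced separators. Logarithmic ratios are known if components may be larger than $k$~\cite{FHL08,Lee17}. Without this relaxation, the polynomial-time ratios we are aware of are linear in $k$~\cite{BMN15}.

\begin{theorem}\label{thm:kvs}
For every fixed $\eps>0$, \kVS has an $O(k^{1/4+\eps})$-approximation that runs in polynomial time, with $k$ part of the input.
\end{theorem}

In {\sc Balanced Hypergraph Partitioning} (\BHP) we split the $n$ vertices of a hypergraph into $p$ parts of size at most $b$, minimizing the weight of the hyperedges that meet more than one part. The standard setting is $b=\lfloor(1+\gamma)n/p\rfloor$ for constants $p$ and $\gamma>0$~\cite{PAY23}. For $p=2$, the bisection algorithm of R\"acke, Schwartz and Stotz~\cite{RSS18} gives ratio $\tO(\sqrt n)$.

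\begin{theorem}\label{thm:bhp}
For all fixed $p\ge2$ and $\eps>0$, \BHP with $b\ge n/p+n^{3/4}$ has a polynomial-time $O(n^{1/4+\eps})$-approximation. The output and the optimum obey the same bound $b$.
\end{theorem}

This covers every fixed $\gamma>0$. It does not cover exact bisection; see Section~\ref{sec:discussion}.

\paragraph{Dense subhypergraphs.}
In {\sc Minimum $k$-Union} (\MkU) we choose $k$ out of $m$ sets so that their union is small, or equivalently, few vertices that span $k$ hyperedges. Dense-subgraph problems of this kind have served to prove that the cut problems above are hard~\cite{Lee17,RSS18,PAY23,ALLS24}. We reduce in the other direction, from the cut problems to a variant of \MkU.

\paragraph{Tightness.}
The following statement is derived in~\cite{CDM17} from the Hypergraph Dense versus Random conjecture.

\begin{hypothesis}\label{hyp}
For every $\eps>0$ there is a constant $r$ such that \MkU with $m$ sets of size at most $r$ has no polynomial-time $m^{1/4-\eps}$-approximation.
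\end{hypothesis}

Under this hypothesis the exponent $1/4$ cannot be lowered in any of our three theorems (Appendix~\ref{app:hard}). The algorithms themselves are unconditional.

\paragraph{Basic terminology.}
A hypergraph $H=(V,E)$ has positive integer weights $c_e$, and $c(Z)=\sum_{e\in Z}c_e$. It comes with a set $T\subseteq V$ of \emph{terminals}, by default $T=V$. We write $\|X\|=|X\cap T|$ and $n=|T|$. A set $X$ \emph{cuts} a hyperedge if it contains some but not all of its vertices, and $\delta(X)$ is the weight of the hyperedges it cuts. For $B\subseteq V$, the hypergraph $H[B]$ consists of the hyperedges entirely inside $B$, and $\delta_B(X)$ is the weight of those cut by $X$. The notation $\tO(\cdot)$ hides powers of $\log|V|$. To \emph{guess} a value means to try all of its polynomially many possibilities and keep the best valid output. Randomness is used only inside two cited subroutines, Facts~\ref{fact:sparsest} and~\ref{fact:lee}.

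\subsection{Decomposition-based approach}

Suppose the optimum $S$ has $k$ terminals and cut weight $\Lambda$. We split the hypergraph along sparse cuts until every \emph{block} has expansion slightly above $\Lambda/k$. Most of $S$ then lies in blocks that it contains almost entirely. With some care, the hyperedges that run between blocks and meet $S$ weigh only $\tO(\Lambda)$. So we can afford to pay for such a hyperedge whenever we touch it, whether or not we cut it. This suggests an \MkU instance with one set for each block.

The difficulty is the word ``almost''. The few vertices of a block that $S$ omits may lie in expensive hyperedges. If blocks must be taken whole, the resulting \MkU instance can be far more expensive than $S$. We cannot discard the offending vertices beforehand either. Whether a vertex is expensive depends on which hyperedges the other chosen blocks pay for.

\subsection{Faithful algorithms}

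Chlamt\'a\v{c}, Dinitz and Krauthgamer~\cite{CDK12} met an obstacle of this kind when reducing low-degree $2$-spanners to {\sc Smallest $m$-Edge Subgraph}. An ordinary approximation for the latter does not combine with the local structure of the spanner. Their remedy was to join local relaxations by shared variables and to demand a \emph{faithful} rounding. Such a rounding may inflate one kind of variable by a factor $f$, may not inflate the other kind, and must always obey a size bound.

We borrow the term for a deterministic condition that resembles this notion. Each block may be shrunk at a \emph{local} cost, and the hyperedges between blocks form a \emph{shared} cost. A faithful solution may inflate the shared cost by $f$. It must keep the local cost of every chosen block below a threshold independent of $f$, and it may choose at most twice as many blocks as the optimum.

\subsection{Log-density and faithfulness}

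The natural LP for this problem has a threshold rounding that is faithful to all variables with no loss, but gives no control on size. We therefore look for a small region of blocks on which to run it. The log-density method of Bhaskara et al.~\cite{BCCFV10} finds such regions by following a caterpillar. It alternates \emph{hair} steps, which intersect with a neighborhood, and \emph{backbone} steps, which expand to one. The \MkU algorithm of~\cite{CDM17} also buys all high-degree elements in advance. We borrow all three devices.

The analysis in~\cite{CDM17} first brings the instance to a normal form with prescribed degrees, and in our problem degrees depend on how the blocks are shrunk. We do not normalize the instance or fix a caterpillar. We close a family of regions under a constant number of operations, and apply them to a region in which the optimum is extremally concentrated. As in~\cite{CDK12}, a backbone step needs the optimum to be regular enough for the step to be counted in both directions. There this regularity is imposed through Sherali-Adams constraints. Here it comes from a potential function, and no hierarchy is needed.

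\subsection{Related work}

The closest earlier results are~\cite{CDM17} and~\cite{RSS18}. From the latter we take the plan of cutting along sparse cuts and then correcting the sizes by dynamic programming. That paper also proves conditional $n^{1/4-\eps}$ hardness for bisection. For positive imbalance, Papp, Anegg and Yzelman~\cite{PAY23} prove several lower bounds, including $n^{1/12-\eps}$ under the conjecture above. Lee~\cite{Lee17} gives an $O(\log k)$-approximation for \kVS in time exponential in $k$, and shows that \kVS is hard if {\sc Densest $k$-Subgraph} is. Ghoshal and Louis~\cite{GL23} give degree-dependent guarantees for \SSVE in time $n^{\mathrm{poly}(n/k)}$. Solving an unconstrained density problem inside a candidate set goes back to~\cite{CDKKR16}, building on~\cite{Cha00}.

\subsection{Outline}

Section~\ref{sec:overview} is an informal account of the argument. Section~\ref{sec:lp} defines the local problem and its LP. Section~\ref{sec:reduction} derives Theorems~\ref{thm:ssve}--\ref{thm:bhp} from a faithful algorithm, which is described in Section~\ref{sec:alg} and analyzed in Section~\ref{sec:analysis}. Section~\ref{sec:discussion} lists open questions.

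\section{Overview of our approach}\label{sec:overview}

This section gives intuition only, and is not used in the proofs.

\subsection{Overview of the reduction}

After decomposing, we keep blocks of roughly equal size and run the faithful algorithm. It returns a set with $O(k)$ terminals and expansion about $n^{1/4}\Lambda/k$. Repeating gives a set with between $k$ and $9k$ terminals. The factor $9$ is harmless, because in every application we use this routine to shave an oversized block. The block is an expander, so the optimum removes only a tiny part of it, and we can afford to remove nine times as much.

\subsection{Overview of our faithful algorithm}

Consider plain \MkU, where the $k$ optimal sets $S$ have a union of size $\Lambda$. Suppose that for some $\alpha$, every region $X$ the algorithm can construct satisfies
\begin{equation}\label{eq:ideal}
|S\cap X|\le k\,(|X|/m)^{\alpha},
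\end{equation}
with equality for some region $X^*$ of size at most $k$.

The sets containing an element of degree $\Delta$ form a region. By~\eqref{eq:ideal}, a typical optimal set therefore has at most $\Lambda(\Delta/m)^\alpha$ elements of degree about $\Delta$. Once we discard the sets that have many more, only about $\Lambda(m/\Delta)^{1-\alpha}$ such elements remain. So all elements of degree above $m^{1-\alpha}$ can be bought for about $\Lambda m^{\alpha(1-\alpha)}$.

Now suppose the other elements of $S\cap X^*$ cost $g$ times the optimal rate $\Lambda/k$ per set. Then the optimum shares them among $g|S\cap X^*|$ sets. A backbone step captures these sets in a region of size about $m^{1-\alpha}|X^*|$. As $X^*$ is tight in~\eqref{eq:ideal}, we get $g\le m^{\alpha(1-\alpha)}\le m^{1/4}$. Hence the LP finds cheap sets inside $X^*$.

To arrive at this situation we raise $\alpha$ from $0$ to $1$ in small steps, moving each time to a region that nearly maximizes $|S\cap X|/|X|^\alpha$. We stop when that region becomes small.

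\section{The local problem and its LP relaxation}\label{sec:lp}

\subsection{Minimum $k$-Union with local costs}

An instance of \LMkU has a set $R$ of \emph{elements} with weights $c_e$, disjoint \emph{blocks} $B_1,\dots,B_m$, an integer $k\ge1$ and a number $\Lambda>0$. Each vertex $v$ of a block has a set $N(v)\subseteq R$, and $N(Y)=\bigcup_{v\in Y}N(v)$. Each block has a family $E_i$ of subsets of $B_i$ and a \emph{local cost}
\[
\pi_i(Y)=\sum_{v\in B_i\setminus Y}a_v+\sum_{h\in E_i\text{ cut by }Y}a_h\qquad(Y\subseteq B_i),
\]
with nonnegative coefficients. Thus $\pi_i(B_i)=0$ and
\begin{equation}\label{eq:subadd}
\pi_i(Y\cap Y')\le\pi_i(Y)+\pi_i(Y').
\end{equation}
The instance is \emph{$\eta$-feasible} if there are a set $S\subseteq[m]$ of size $k$ and subsets $S_i\subseteq B_i$, $i\in S$, with $\pi_i(S_i)\le\eta$ and $c(\bigcup_{i\in S}N(S_i))\le\Lambda$.

\begin{definition}\label{def:faithful}
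A \emph{factor $f$ faithful solution} is a set $J\subseteq[m]$ with subsets $Y_i\subseteq B_i$, $i\in J$, such that
\begin{enumerate}
\item $\pi_i(Y_i)\le1/2$ for every $i\in J$,
\item $c(\bigcup_{i\in J}N(Y_i))\le f\Lambda|J|/k$, and
\item $1\le|J|\le2k$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:core}
For every fixed integer $q\ge1$ there are a constant $C_q\ge100$ and a deterministic algorithm with the following guarantee. Given an integer $L\ge\log_2(4m)$ and an instance that is $\eta$-feasible for $\eta=1/(C_qL)$, it finds a factor $O(L^3m^{1/4+2/q})$ faithful solution, in time polynomial in $L$ and the input size.
\end{theorem}

\subsection{LP relaxation and threshold rounding}

For $Z\subseteq R$, the \emph{value} of block $i$ is
\[
\val_i(Z)=\max\big(\{0\}\cup\{1-2\pi_i(Y):Y\subseteq B_i,\ N(Y)\subseteq Z\}\big),
\]
and $\val_X=\sum_{i\in X}\val_i$ for $X\subseteq[m]$. The function $\val_i$ is monotone and takes values in $[0,1]$. It satisfies
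\begin{equation}\label{eq:valcap}
\val_i(Z\cap Z')\ge\val_i(Z)+\val_i(Z')-1.
\end{equation}
This follows from~\eqref{eq:subadd} if both values on the right are positive, and is trivial otherwise.

\begin{lemma}\label{lem:lp}
Given $X\subseteq[m]$, $Z\subseteq R$ and $\mu>0$, we can find in polynomial time a set $Z'\subseteq R\setminus Z$ that maximizes the \emph{profit} $\mu\,\val_X(Z\cup Z')-c(Z')$, together with sets $Y_i$ attaining the positive values. We can also minimize $\pi_i(Y)+\mu\,c(N'(Y))$ over $Y\subseteq B_i$, for any given sets $N'(v)\subseteq R$.
\end{lemma}
\begin{proof}
Solve the following LP, with all variables in $[0,1]$. It has one local relaxation per block, and these are joined by the variables $z_e$.
\begin{align*}
\max\quad&\mu\sum_{i\in X}\Big(y_i-2\sum_{v\in B_i}a_v(y_i-x_v)-2\sum_{h\in E_i}a_hx_h\Big)-\sum_{e\in R\setminus Z}c_ez_e\\
\text{s.t.}\quad&x_v\le y_i\quad(v\in B_i),\qquad x_h\ge x_u-x_v\quad(u,v\in h),\qquad z_e\ge x_v\quad(e\in N(v)\setminus Z).
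\end{align*}
Its integral optimum is the maximum profit. For a uniform $\theta\in[0,1]$, select the blocks, vertices and elements whose variables exceed $\theta$. Block $i$ is selected with probability $y_i$, and element $e$ with probability $z_e$. Vertex $v$ is missing from a selected block $i$ with probability $y_i-x_v$, and $h$ is cut with probability at most $x_h$. So the expected objective is at least the LP value, and the best threshold is optimal. The second claim follows in the same way, with a single block and $y_i=1$.
\end{proof}

We write $\op{Buy}(X,Z,\mu)$ for the set $Z'$ found by the lemma, taking $Z'=\emptyset$ if the maximum profit is zero. If the profit is positive, then the set $J$ of blocks in $X$ with positive value satisfies
\begin{equation}\label{eq:profit}
J\ne\emptyset,\qquad c(Z')\le\mu|J|,\qquad\text{and}\qquad\pi_i(Y_i)\le\tfrac12,\ \ N(Y_i)\subseteq Z\cup Z'\ \text{ for all }i\in J.
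\end{equation}

\section{Reduction of cut problems to faithful algorithms}\label{sec:reduction}

Throughout this section $q=\lceil4/\eps\rceil$ and $L=\lceil\log_2(4n)\rceil$. We take $\eta\le1/100$ and $f=\tO(n^{1/4+2/q})$ from Theorem~\ref{thm:core}.

\subsection{Decomposition into blocks}

\begin{fact}[\cite{LR99,LLR95}]\label{fact:sparsest}
The minimum of $\delta(X)/\|X\|$ over sets with $1\le\|X\|\le n/2$ can be approximated in polynomial time within a factor $\beta=O(\log|V|)$.\footnote{The usual proof applies to hypergraphs. Solve the metric LP with one length per hyperedge and a unit demand between every two terminals. Each coordinate of Bourgain's embedding is the distance to a set, so it varies on a hyperedge by at most that hyperedge's length. Output the best threshold cut.}
\end{fact}

We cut recursively as in~\cite{KVV04}, improving each cut by a minimum-cut computation as in~\cite{LR04}. The improvement makes the cost bound hold locally, around every set.

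\begin{lemma}\label{lem:decomp}
Given $\psi>0$, we can partition $V$ into blocks in polynomial time so that the following holds. Let $R$ be the set of hyperedges not contained in a block, and let $N(X)$ be the set of those that meet $X$. Then for every $X\subseteq V$,
\begin{enumerate}
\item[(a)] $\delta_B(X)\ge\psi\min\{\|B\cap X\|,\|B\setminus X\|\}$ for every block $B$, and
\item[(b)] $c(N(X))\le L\,(\delta(X)+\beta\psi\|X\|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with the single block $V$. Suppose Fact~\ref{fact:sparsest}, applied to some $H[B]$, finds $A_0$ with $1\le\|A_0\|\le\|B\|/2$ and $\delta_B(A_0)<\beta\psi\|A_0\|$. Find $A\subseteq A_0$ minimizing the submodular function $\delta_B(A)-\beta\psi\|A\|$, and split $B$ into $A$ and $B\setminus A$. The minimum is negative, so $\|A\|\ge1$. The process therefore stops after fewer than $n$ splits, and then (a) holds.

For (b), fix a split, and let $w$ be the weight of the hyperedges of $H[B]$ that are cut by $A$ and contained in $X$. A hyperedge of $H[B]$ cut by $A\setminus X$ is not contained in $X$. Either it is cut by $A$, or it lies inside $A$ and is cut by $X$. Hence
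$\delta_B(A\setminus X)\le\delta_B(A)-w+\delta_A(X)$.
The choice of $A$ gives $\delta_B(A\setminus X)\ge\delta_B(A)-\beta\psi\|A\cap X\|$, so
\[
w\le\delta_A(X)+\beta\psi\|A\cap X\|.
\]
Every vertex, and so every hyperedge, lies in at most $\log_2n$ of the sets $A$. Summing over the splits, the hyperedges of $R$ contained in $X$ weigh at most $(\delta(X)+\beta\psi\|X\|)\log_2n$. The other hyperedges of $N(X)$ are cut by $X$.
\end{proof}

\begin{lemma}\label{lem:giant}
Consider any partition of $V$ in which the hyperedges meeting more than one part weigh at most $\Lambda$. For every block $B$ with $\|B\|>3\Lambda/\psi$, some part $P$ has $\|B\setminus P\|\le\Lambda/\psi$.
\end{lemma}
\begin{proof}
Add parts one by one until their union has more than $\Lambda/\psi$ terminals of $B$. By (a), the union then misses at most $\Lambda/\psi$ of them. So the last part $P$ has $\|B\cap P\|\ge\|B\|-2\Lambda/\psi>\Lambda/\psi$. Now apply (a) to $P$.
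\end{proof}

\subsection{Cuts of a given size in hypergraphs}

\begin{theorem}\label{thm:cut}
There is $F=\tO(n^{1/4+2/q})$ with the following property. Suppose we are given $k\ge1$ and $\Lambda>0$ such that some $S\subseteq V$ has $\|S\|=k$ and $\delta(S)\le\Lambda$. Then we can find in polynomial time a set $X$ of each of the following kinds:
\begin{enumerate}
\item[(i)] $1\le\|X\|\le8k$ and $\delta(X)\le F\Lambda\|X\|/k$;
\item[(ii)] $k\le\|X\|\le9k$ and $\delta(X)\le F\Lambda$;
\item[(iii)] $1\le\|X\|\le k$ and $\delta(X)\le F\Lambda\|X\|/k$.
\end{enumerate}
\end{theorem}

Part (iii) is a true approximation for small-set expansion in hypergraphs.

\begin{proof}
(i) Apply Lemma~\ref{lem:decomp} with $\psi=4\Lambda/(\eta k)$. Then $c(N(S))\le\tau\Lambda$, where $\tau=L(1+4\beta/\eta)=\tO(1)$. Give every block that has a terminal the local cost
\[
\pi_B(Y)=\big(\|B\setminus Y\|+\delta_B(Y)/\psi\big)\big/\|B\|,
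\]
and call it \emph{good} if $\pi_B(S\cap B)\le\eta$.

A block that is not good has $\|S\cap B\|\le2\delta_B(S)/(\eta\psi)$. If $\|S\cap B\|\le\|B\setminus S\|$, this is immediate from (a). Otherwise (a) gives $\|B\setminus S\|\le\delta_B(S)/\psi$, and so $\eta\|B\|<2\delta_B(S)/\psi$. Since $\sum_B\delta_B(S)\le\Lambda$, the good blocks contain at least $k/2$ terminals of $S$. For later use, we rely only on their containing $k/4$.

Group the blocks by $\|B\|\in[s,2s)$, with $s$ a power of two. In some group the number $\kappa$ of good blocks satisfies
\begin{equation}\label{eq:class}
k/(8L)\le\kappa s\le2k,
\end{equation}
where the upper bound holds because $S$ contains at least half the terminals of a good block. Guess $s$ and $\kappa$. The blocks of this group, with element set $R$, target $\kappa$ and bound $\tau\Lambda$, form an $\eta$-feasible instance. Theorem~\ref{thm:core} returns sets $Y_B$ in $t$ blocks, where $1\le t\le2\kappa$. Their union $X$ has $ts/2\le\|X\|\le2ts\le8k$ and
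\[
\delta(X)\le c(N(X))+\sum_B\delta_B(Y_B)\le f\tau\Lambda t/\kappa+\psi ts\le F_1\Lambda\|X\|/k,
\]
where $F_1=16Lf\tau+8/\eta$.

(ii) Grow $X$ from $\emptyset$. While $r=k-\|X\|$ is positive, regard only the terminals outside $X$ as terminals. The number of these in $S$ is some $k'\in[r,k]$. Run (i) for every $k'\in[r,k]$, and add to $X$ an output that satisfies (i) for its value of $k'$. A set with $x$ new terminals has cut weight at most $F_1\Lambda\min\{x/r,8\}$. The ratios $x/r$ of all rounds but the last sum to at most $1+\ln k\le L$. Since $\delta$ is subadditive, we end with $\delta(X)\le(L+8)F_1\Lambda$ and $k\le\|X\|\le9k$.

(iii) Return to~\eqref{eq:class}. If $\kappa\ge8$, use the target $\lfloor\kappa/8\rfloor\ge\kappa/16$ in place of $\kappa$. Then $\|X\|\le\kappa s/2\le k$, and the bound on $\delta(X)$ grows by a factor of at most $16$.

If $\kappa<8$, guess a good block $B$ of the group, so that $k/(64L)\le\|B\|\le2k$. By Lemma~\ref{lem:lp}, find $Y\subseteq B$ minimizing $\pi_B(Y)/\eta+c(N(Y))/(\tau\Lambda)$. The set $S\cap B$ shows that the minimum is at most $2$. Hence $\|Y\|\ge(1-2\eta)\|B\|$ and
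\[
\delta(Y)\le2\tau\Lambda+2\eta\psi\|B\|\le(2\tau+16)\Lambda.
\]
The set $Y\setminus S$ has $k'\le\eta\|B\|$ terminals, and $\delta_Y(Y\setminus S)\le\Lambda$. Guess $k'$ and apply (ii) in $H[Y]$ to get $X'$, taking $X'=\emptyset$ if $k'=0$. Then $X=Y\setminus X'$ satisfies
\[
k/(128L)\le(1-11\eta)\|B\|\le\|X\|\le\|Y\cap S\|\le k,
\]
and $\delta(X)\le\delta(Y)+\delta_Y(X')=\tO(f)\Lambda$. Let $F$ be the largest of the factors obtained.
\end{proof}

\subsection{Small set vertex expansion}

For a graph $G$, let $H_G$ be the hypergraph on $V(G)\cup E(G)$ with terminals $V(G)$ and a unit-weight hyperedge $h_v=\{v\}\cup\{e\in E(G):v\in e\}$ for each $v\in V(G)$. If $\hat S$ consists of $S\subseteq V(G)$ and all edges meeting $S$, then $\delta(\hat S)=|\partial S|$. Conversely, for any $X$, the set $X^\circ=\{v:h_v\subseteq X\}$ satisfies
\begin{equation}\label{eq:interior}
|\partial X^\circ|\le\delta(X)\qquad\text{and}\qquad\|X\|-\delta(X)\le|X^\circ|\le\|X\|.
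\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:ssve}]
Let $S$ be optimal. By guessing, assume that $|S|=k$ and that $\Lambda=|\partial S|$ is known. If $\Lambda=0$, output a smallest connected component. Otherwise let $\phi=\Lambda/k$, and take $F$ and $\tau$ from above.

\emph{Case 1: $\phi\le1/(2F)$.} Apply (iii) to $H_G$. Then $\delta(X)\le\|X\|/2$, so by~\eqref{eq:interior} the set $X^\circ$ is nonempty and has expansion at most $2F\phi$.

\emph{Case 2: $\phi\ge1/(4\tau)$.} Use the hypergraph on $V(G)$ that has one hyperedge for each closed neighborhood. In it, $|\partial X|\le\delta(X)\le|\partial X|+|X|$. So (iii) gives expansion at most $F(\phi+1)\le(1+4\tau)F\phi$.

\emph{Case 3: $1/(2F)<\phi<1/(4\tau)$.} Follow the proof of (i) on $H_G$ and $\hat S$. Now $\psi=4\phi/\eta\le1$ and $c(N(\hat S))\le\tau\Lambda\le k/4$. Discard every block containing a terminal $v$ with $h_v\in R$. Such a $v$ is isolated in $H_G[B]$, so by (a) it is the only terminal of its block. We therefore discard at most $c(N(\hat S))\le k/4$ terminals of $\hat S$. The remaining good blocks contain at least $k/4$, which is all that the proof of (i) requires.

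In each selected block, every terminal $v$ has $h_v\subseteq B$. So the block contributes at least
\[
\|Y_B\|-\delta_B(Y_B)\ge(1-\pi_B(Y_B))\|B\|\ge\|B\|/2
\]
vertices to $X^\circ$. Thus $X^\circ$ has expansion at most $2F\phi$ and size at most $8k$. If its size exceeds $k$, keep any $k$ of its vertices. Their boundary has size at most $|\partial X^\circ|+|X^\circ|\le8k(2F\phi+1)\le32F\phi k$.
\end{proof}

\subsection{Separators and balanced partitions}

\begin{fact}[{\cite[Theorem 1.1]{Lee17}}]\label{fact:lee}
Given an instance of \kVS, one can delete $O(\log k)\cdot\OPT$ vertices in polynomial time so that every component has at most $2k$ vertices.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:kvs}]
Apply Fact~\ref{fact:lee}. The optima of the resulting components sum to at most $\OPT$. So it suffices to treat a connected graph $G$ with $k<n\le2k$ vertices. Guess its optimum $\Lambda$, and decompose $H_G$ with $\psi=18\Lambda/n$. Property (b) with $X=V$ gives $c(R)\le18L\beta\Lambda$.

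At most one block $B$ has more than $k$ terminals. Suppose there is one. Deleting $h_v$ for the vertices $v$ of an optimal separator leaves components with at most $k$ terminals each. By Lemma~\ref{lem:giant}, one of them, $P$, has $k'=\|B\setminus P\|\le n/18$. Note that $k'\ge1$. Guess $k'$ and apply (ii) in $H_G[B]$. The resulting set $X$ has $\|X\|\le n/2\le k$ and $\|B\setminus X\|\le\|B\cap P\|\le k$. Split $B$ into $X$ and $B\setminus X$.

Finally, delete every $v$ for which $h_v$ meets more than one piece. Adjacent surviving vertices lie in the same piece, so the solution is feasible. Its size is at most $(18L\beta+F)\Lambda=O(k^{1/4+\eps})\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bhp}]
If $\OPT=0$, dynamic programming over the connected components finds an optimal solution. Otherwise guess a power of two $\Lambda\in[\OPT,2\OPT)$ and decompose with $\psi=9\Lambda/n^{3/4}$. Then $c(R)\le9L\beta n^{1/4}\Lambda$. Call a block \emph{big} if it has more than $n^{3/4}$ vertices. By Lemma~\ref{lem:giant}, for each big block $B$ there is an optimal part $P_B$ with $k_B=|B\setminus P_B|\le n^{3/4}/9$. Moreover, $\sum_B\delta_B(P_B)\le\OPT$.

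For each big block, run (ii) in $H[B]$ with every size and every power of two up to $2\Lambda$ as the bound. List $\emptyset$ and all outputs of size at most $n^{3/4}$. If $k_B\ge1$ then $\delta_B(P_B)>0$ by (a). So the list always contains a set $X_B$ with $|X_B|\ge k_B$ and $\delta_B(X_B)\le2F\delta_B(P_B)$.

By dynamic programming over the $(n+1)^p$ vectors of part sizes, choose for each big block a listed set $X$ and a part for $B\setminus X$. Do so minimizing $\sum_B\delta_B(X)$, subject to all sizes being at most $b$. Assigning $B\setminus X_B$ to $P_B$ is feasible, so the minimum is at most $2F\cdot\OPT$.

The chosen sets $X$ and the remaining blocks have size at most $n^{3/4}$ each. Add them one at a time to the currently smallest part. That part has size at most $n/p$, so the bound $b$ is respected. The total cost is at most $c(R)+2F\cdot\OPT$.
\end{proof}

\section{Structure of our faithful algorithm}\label{sec:alg}

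It remains to prove Theorem~\ref{thm:core}. We return to the notation of Section~\ref{sec:lp}.

\subsection{Parametrization}

Let $M=m^{1/q}$. Define constants by $t_q=1$ and, for $j=q-1,\dots,0$,
\[
s_j=q+t_{j+1}+2,\qquad t_j=2q\,s_j.
\]
Set
\[
\eta=\frac1{8(2t_0+1)L},\qquad\mu_0=2^{14}\,8^qL^3\lceil M^2m^{1/4}\rceil\,\frac\Lambda k.
\]
Here $\mu_0$ is the price per block that we are willing to pay. We will find a faithful solution with factor $2\mu_0k/\Lambda$.

\subsection{Regions and operations}

A \emph{region} $U$ is a subset of $[m]$ together with a set $U_i\subseteq B_i$ for each $i\in U$. Sizes and set operations refer to the indices. The region $\Uall$ has all indices, with $\Uall_i=B_i$. The \emph{degree} of an element $e$ in $U$ is the number of $i\in U$ with $e\in N(U_i)$. Let $\op{High}(U,\Delta)$ be the set of elements of degree greater than $\Delta$.

The following operations produce a new region from regions $U$ and $X$. Only \op{Trim} changes the sets $U_i$.
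\begin{itemize}
\item $\op{Single}(U,i)$ keeps only the index $i\in U$.
\item $\op{Hair}(U,e)$ keeps the $i\in U$ with $e\in N(U_i)$.
\item $\op{Backbone}(U,X,\Delta,\mu,\theta)$ computes $Z'=\op{Buy}(X,\op{High}(U,\Delta),\mu)$, and keeps the $i\in U$ with $c(N(U_i)\cap Z')>\theta$.
\item $\op{Trim}(U,\Delta,\rho)$ finds, for each $i\in U$, a set $Y\subseteq B_i$ minimizing
\[
\pi_i(Y)/\eta+c\big(N(Y\cap U_i)\setminus\op{High}(U,\Delta)\big)/\rho.
\]
It replaces $U_i$ by $U_i\cap Y$ if the minimum is at most $2$, and drops $i$ otherwise.
\item $\op{Remove}(X,U,\Delta,s)$ drops from $X$ the indices in $\op{Pack}(U,\Delta,s)$, defined below.
\end{itemize}
The parameter $\mu$ ranges over $2^a\mu_0$ and $\rho$ over $2^a\cdot2q\Lambda$, for integers $|a|\le L$. The thresholds $\Delta,\theta\ge0$ are arbitrary, and each gives at most $m+1$ different outcomes. All ties are broken by a fixed rule.

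For a region $U^*$, let $\cF_0(U^*)=\{U^*\}$. Let $\cF_{t+1}(U^*)$ consist of $\cF_t(U^*)$ and all results of one operation on its members, where \op{Remove} may use any $s\le t$.

The set $G=\op{Pack}(U,\Delta,s)$ is built greedily from $G=\emptyset$. Let $Z=\op{High}(U,\Delta)$. While $|G|<k$, look for $X\in\cF_s(U)$ with $|X|\le k$ such that $\op{Buy}(X\setminus G,Z,\mu_0)$ has positive profit. If there is none, stop. Otherwise add to $G$ the set $J$ of~\eqref{eq:profit}, and record its sets $Y_i$. At the end,
\begin{equation}\label{eq:pack}
|G|<2k\qquad\text{and}\qquad c\Big(\bigcup_{i\in G}N(Y_i)\Big)\le c(Z)+\mu_0|G|.
\end{equation}

The family $\cF_{t+1}$ refers only to families $\cF_s$ with $s\le t$, so the definition is not circular. Induction on the depth gives three facts.
\begin{itemize}
\item For fixed $t$, the family $\cF_t(U)$ has polynomial size and can be computed in polynomial time.
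\item If $U'\in\cF_t(U)$, then $U'\subseteq U$ and $\cF_s(U')\subseteq\cF_{t+s}(U)$.
\item By~\eqref{eq:subadd}, every $U\in\cF_t(\Uall)$ has $\pi_i(U_i)\le2\eta t$ for all $i\in U$.
\end{itemize}

\subsection{Algorithm description}

\begin{center}\fbox{\begin{minipage}{0.93\textwidth}
\textbf{Faithful-M$k$U}

\smallskip
For every $U\in\cF_{t_0}(\Uall)$, every $\Delta$ and every $s\le t_0$, compute $G=\op{Pack}(U,\Delta,s)$ and do the following.
\begin{enumerate}
\item If $|G|\ge k$ and $c(\op{High}(U,\Delta))\le\mu_0k$, output $G$ with its recorded sets, and halt.
\item If $|G|<k$ and $\op{Buy}(G,\emptyset,\mu_0)$ has positive profit, output the corresponding $J$ and sets $Y_i$ from~\eqref{eq:profit}, and halt.
\end{enumerate}
\end{minipage}}\end{center}

By~\eqref{eq:profit} and~\eqref{eq:pack}, any output is a factor $2\mu_0k/\Lambda$ faithful solution.

\section{Performance guarantee of our faithful algorithm}\label{sec:analysis}

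Fix $S$ and $(S_i)_{i\in S}$ witnessing $\eta$-feasibility. Assume for contradiction that the algorithm produces no output.

\begin{definition}\label{def:stage}
Let $0\le j<q$ and $\alpha=j/q$. A \emph{stage-$j$ pair} is a region $U\in\cF_{js_0}(\Uall)$ with a nonempty set $A\subseteq S\cap U$ such that, writing $\Phi=|A|/|U|^\alpha$,
\begin{enumerate}
\item[(P1)] $|U|\ge k$,
\item[(P2)] $\Phi\ge8^{-j}k/m^\alpha$, and
\item[(P3)] $|A\cap X|\le M\Phi|X|^\alpha$ for every nonempty $X\in\cF_{s_j}(U)$.
\end{enumerate}
\end{definition}

The pair $(\Uall,S)$ is a stage-$0$ pair. In the next two subsections we fix a stage-$j$ pair $(U,A)$. We repeatedly use $\alpha(1-\alpha)\le1/4$.

\subsection{Hair steps: bounding the maximum degree}

\begin{lemma}\label{lem:trim}
Let $\Delta=|U|/m^\alpha$. There is $U'\in\cF_q(U)$ such that $|A\cap U'|\ge|A|/2$ and $c(\op{High}(U',\Delta))\le\mu_0k$.
\end{lemma}
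\begin{proof}
Put $\Delta_\ell=|U|/M^\ell$, so that $\Delta_j=\Delta$. We define regions $U=U^0,U^1,\dots,U^j=U'$ with $U^\ell\in\cF_\ell(U)$. Write $R_\ell=R\setminus\op{High}(U^\ell,\Delta_\ell)$, and note that $R_0=R$.

Let $\ell<j$. For $e\in R_\ell$, the region $\op{Hair}(U^\ell,e)$ has size at most $\Delta_\ell$. By (P3) it contains at most $M\Phi\Delta_\ell^\alpha=M^{1-\ell\alpha}|A|$ members of $A$. Therefore
\[
\sum_{i\in A\cap U^\ell}c\big(N(S_i\cap U_i^\ell)\cap R_\ell\big)\le\Lambda M^{1-\ell\alpha}|A|.
\]
Choose an allowed $\rho$ between $2q\Lambda M^{1-\ell\alpha}$ and $4q\Lambda M^{1-\ell\alpha}$, and let $U^{\ell+1}=\op{Trim}(U^\ell,\Delta_\ell,\rho)$. At most $|A|/(2q)$ terms of the sum exceed $\rho$. Every other $i\in A\cap U^\ell$ survives, as $Y=S_i$ shows. After $j$ steps, at least half of $A$ remains.

Every $i\in U^{\ell+1}$ has $c(N(U_i^{\ell+1})\cap R_\ell)\le2\rho$. Every element of $R_\ell\setminus R_{\ell+1}$ has degree above $\Delta_{\ell+1}$ in $U^{\ell+1}$. Double counting gives
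\[
c(R_\ell\setminus R_{\ell+1})\le\frac{2\rho|U|}{\Delta_{\ell+1}}\le8q\Lambda M^{2+\ell(1-\alpha)}\le8q\Lambda M^2m^{\alpha(1-\alpha)}.
\]
These $j$ sets cover $R\setminus R_j=\op{High}(U',\Delta)$. Its weight is thus at most $8q^2M^2m^{1/4}\Lambda\le\mu_0k$.
\end{proof}

Fix this $U'$ and $\Delta$. Let $Z=\op{High}(U',\Delta)$ and $G=\op{Pack}(U',\Delta,t_{j+1})$. Since $js_0+q\le t_0$, we have $U'\in\cF_{t_0}(\Uall)$, and the algorithm examines $G$.

\begin{lemma}\label{lem:pack}
We have $|G|<k$ and $|G\cap A|<|A|/4$.
\end{lemma}
\begin{proof}
If $|G|\ge k$, Step 1 produces an output. For the second claim we bound $k/|A|$ in two ways. By (P2), $k/|A|\le8^j(m/|U|)^\alpha$. Applying (P3) to a single member of $A$ gives $M\Phi\ge1$, so by (P1), $k/|A|\le|U|^{1-\alpha}/\Phi\le M|U|^{1-\alpha}$. The geometric mean of the two bounds, with weights $1-\alpha$ and $\alpha$, gives
\[
k/|A|\le8^qMm^{\alpha(1-\alpha)}.
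\]
Hence $\mu_0|A|\ge2^{14}\Lambda$. If $|G\cap A|\ge|A|/4$, then buying $\bigcup_{i\in S}N(S_i)$ for $G$ has profit at least $\mu_0(1-2\eta)|A|/4-\Lambda>0$, and Step 2 produces an output.
\end{proof}

\subsection{Backbone steps: concentrated regions are large}

For $i\in A\cap U'$ let $N_i=N(S_i\cap U'_i)$. By~\eqref{eq:subadd}, $\pi_i(S_i\cap U_i')\le(2t_0+1)\eta=1/(8L)$, so
\begin{equation}\label{eq:near1}
\val_i(N_i)\ge1-1/(4L).
\end{equation}
We first pass to a part of the optimum in which no block pays much when each element's weight is split equally among its users. The proof uses Rosenthal's potential~\cite{Ros73}.

\begin{lemma}\label{lem:balance}
Let $\lambda=8L\Lambda/|A|$. There is $A'\subseteq(A\cap U')\setminus G$ with $|A'|\ge|A|/8$ such that, writing $d_e=|\{i\in A':e\in N_i\}|$,
\begin{equation}\label{eq:load}
\sum_{e\in N_i}c_e/d_e\le\lambda\qquad\text{for all }i\in A'.
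\end{equation}
\end{lemma}
\begin{proof}
The set $A_1=(A\cap U')\setminus G$ has size at least $|A|/4$. Choose $A'\subseteq A_1$ minimizing
\[
\sum_ec_e\Big(1+\frac12+\dots+\frac1{d_e}\Big)-\lambda|A'|.
\]
Deleting $i$ cannot decrease this quantity, which gives~\eqref{eq:load}. The first sum always lies in $[0,L\Lambda]$. Comparing $A'$ with $A_1$ therefore gives $|A'|\ge|A_1|-L\Lambda/\lambda\ge|A|/8$.
\end{proof}

\begin{lemma}\label{lem:backbone}
If $X\in\cF_{t_{j+1}}(U')$ is nonempty and $|A'\cap X|\ge\Phi|X|^\alpha/(8M)$, then $|X|>k$.
\end{lemma}
\begin{proof}
Suppose $|X|\le k$. Let $C=A'\cap X$, a nonempty subset of $X\setminus G$, and let $W=\bigcup_{i\in C}N_i$. For $0\le a\le L$ put
\[
Z_a=\op{Buy}(X\setminus G,Z,2^a\mu_0),\qquad v_a=\val_C(Z\cup Z_a).
\]

\emph{Some $Z_a$ shares much weight with $W$.} For any $Q\subseteq R$, the profit of $Z_a\cup(Q\setminus Z)$ is at most that of $Z_a$. As values are monotone, it follows that
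\begin{equation}\label{eq:opt}
c(Q)\ge2^a\mu_0\big(\val_C(Z\cup Q)-v_a\big).
\end{equation}
The procedure \op{Pack} stopped with $|G|<k$, so the profit at price $\mu_0$ is zero. Thus $Z_0=\emptyset$ and $v_0=0$. Next take $a=L$ and $Q=W$ in~\eqref{eq:opt}. Since $2^L\mu_0\ge4\Lambda$ and $c(W)\le\Lambda$, inequality~\eqref{eq:near1} gives
\[
v_L\ge\big(1-\tfrac1{4L}\big)|C|-\tfrac14\ge|C|/2.
\]
So some $a<L$ has $v_{a+1}-v_a\ge|C|/(2L)$. Put $\mu=2^a\mu_0$ and $Q=Z_{a+1}\cap W$. The set $Z\cup Q$ contains $(Z\cup Z_{a+1})\cap W$. By~\eqref{eq:valcap} and~\eqref{eq:near1}, $\val_C(Z\cup Q)\ge v_{a+1}-|C|/(4L)$. Now~\eqref{eq:opt} gives $c(Q)\ge\mu|C|/(4L)$. Also $c(Z_{a+1})\le2\mu|X|$, because the profit of $Z_{a+1}$ is nonnegative. With $d=\mu/(8L\lambda)$, these bounds read
\begin{equation}\label{eq:two}
c(Q)\ge2d\lambda|C|,\qquad c(Z_{a+1})\le16Ld\lambda|X|.
\end{equation}

\emph{The step from $Z_{a+1}$ reaches few blocks.} For $i\in U'$ let
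\[
g_i=c(N(U'_i)\cap Z_{a+1})/(d\lambda).
\]
The set $Z_{a+1}$ is disjoint from $Z$, so its elements have degree at most $\Delta$ in $U'$. By~\eqref{eq:two},
\begin{equation}\label{eq:few}
\sum_{i\in U'}g_i\le16L\Delta|X|.
\end{equation}

\emph{It reaches many optimal blocks.} Summing~\eqref{eq:load} over $C$ shows that the elements of $W$ with $d_e<d$ weigh at most $d\lambda|C|$. Hence $Q'=\{e\in Q:d_e\ge d\}$ has $c(Q')\ge d\lambda|C|$. For $i\in A'$, the sum $\sum_{e\in N_i\cap Q'}c_e/d_e$ is at most $\lambda$ by~\eqref{eq:load}. It is also at most $\lambda g_i$, because $d_e\ge d$. These sums add up to $c(Q')$ over $i\in A'$, so
\begin{equation}\label{eq:many}
\sum_{i\in A'}\min\{1,g_i\}\ge d|C|.
\end{equation}

\emph{Conclusion.} Let $X_\theta=\{i\in U':g_i>\theta\}$. Both $U'$ and $X$ lie in $\cF_{q+t_{j+1}}(U)$. From them we obtain $X_\theta$ by one \op{Remove} and one \op{Backbone} operation, so $X_\theta\in\cF_{s_j}(U)$. Using~\eqref{eq:many}, then (P3), then Jensen's inequality with~\eqref{eq:few},
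\[
d|C|\le\int_0^1|A\cap X_\theta|\,\mathrm d\theta\le M\Phi\int_0^1|X_\theta|^\alpha\,\mathrm d\theta\le M\Phi\,(16L\Delta|X|)^\alpha.
\]
Since $|C|\ge\Phi|X|^\alpha/(8M)$, we get $d\le128LM^2\Delta^\alpha$. Substituting the values of $\lambda$ and $\Delta$, and then using (P2),
\[
\mu_0\le\mu=8L\lambda d\le\frac{2^{13}L^3M^2\Lambda}{\Phi\,m^{\alpha^2}}\le2^{13}\,8^qL^3M^2m^{\alpha(1-\alpha)}\frac\Lambda k<\mu_0,
\]
a contradiction.
\end{proof}

\subsection{Approximation guarantee}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
We show that a stage-$j$ pair with $j<q-1$ yields a stage-$(j+1)$ pair. Let $\alpha'=\alpha+1/q$, and let $\Psi(X)=|A'\cap X|/|X|^{\alpha'}$ for nonempty regions $X$. Start from $X=U'$. While some region of $\cF_{s_{j+1}}(X)$ has $\Psi$-value above $M\Psi(X)$, replace $X$ by it. The values encountered lie in $[1/m,m]$, so there are at most $2q$ replacements. The final region therefore lies in $\cF_{t_{j+1}}(U')\subseteq\cF_{(j+1)s_0}(\Uall)$, and
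\[
\Psi(X)\ge\Psi(U')\ge\frac{|A|}{8|U|^{\alpha'}}\ge\frac{\Phi}{8M}\ge8^{-(j+1)}\frac{k}{m^{\alpha'}}.
\]
The pair $(X,A'\cap X)$ satisfies (P2) by this inequality and (P3) by the stopping rule. It satisfies (P1) by Lemma~\ref{lem:backbone}, since $|A'\cap X|\ge\Phi|X|^{\alpha}/(8M)$.

By induction there is a stage-$(q-1)$ pair. For this pair $\Phi\le|U|^{1/q}\le M$. So for any $i\in A'$, the region $\op{Single}(U',i)\in\cF_{t_q}(U')$ meets the hypothesis of Lemma~\ref{lem:backbone}. The lemma gives $1>k$, which is false. Hence the algorithm produces an output.
\end{proof}

\section{Discussion and Future Directions}\label{sec:discussion}

We have not improved the $\tO(\sqrt n)$ ratio of~\cite{RSS18} for exact hypergraph bisection. Our algorithm may replace the blocks of the optimum by other blocks of similar size. With no slack in the balance, it would also have to match their total size exactly. Can this be done at ratio $n^{1/4+\eps}$?

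The exponent of our running time grows very quickly with $1/\eps$, since we enumerate all short sequences of operations. We do not know whether time $n^{O(1/\eps)}$ suffices. It would also be interesting to treat a growing number of parts and to minimize the largest boundary of a part. That objective is the partitioning analogue of the maximum-degree objective of~\cite{CDK12}.

{\small
\begin{thebibliography}{CDKKR16}

\bibitem[ALLS24]{ALLS24}
A.~Anand, E.~Lee, J.~Li, and T.~Saranurak. Approximating small sparse cuts. arXiv:2403.08983, 2024.

\bibitem[BCCFV10]{BCCFV10}
A.~Bhaskara, M.~Charikar, E.~Chlamt\'a\v{c}, U.~Feige, and A.~Vijayaraghavan. Detecting high log-densities: an $O(n^{1/4})$ approximation for densest $k$-subgraph. In {\em STOC}, 2010.

\bibitem[BMN15]{BMN15}
W.~Ben-Ameur, M.-A.~Mohamed-Sidi, and J.~Neto. The $k$-separator problem: polyhedra, complexity and approximation results. {\em J. Comb. Optim.}, 29, 2015.

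\bibitem[CDK12]{CDK12}
E.~Chlamt\'a\v{c}, M.~Dinitz, and R.~Krauthgamer. Everywhere-sparse spanners via dense subgraphs. In {\em FOCS}, 2012.

\bibitem[CDKKR16]{CDKKR16}
E.~Chlamt\'a\v{c}, M.~Dinitz, C.~Konrad, G.~Kortsarz, and G.~Rabanca. The densest $k$-subhypergraph problem. In {\em APPROX}, 2016.

\bibitem[CDM17]{CDM17}
E.~Chlamt\'a\v{c}, M.~Dinitz, and Y.~Makarychev. Minimizing the union: tight approximations for small set bipartite vertex expansion. In {\em SODA}, 2017. arXiv:1611.07866.

\bibitem[Cha00]{Cha00}
M.~Charikar. Greedy approximation algorithms for finding dense components in a graph. In {\em APPROX}, 2000.

\bibitem[FHL08]{FHL08}
U.~Feige, M.~Hajiaghayi, and J.~R. Lee. Improved approximation algorithms for minimum weight vertex separators. {\em SIAM J. Comput.}, 38(2), 2008.

\bibitem[GL23]{GL23}
S.~Ghoshal and A.~Louis. New approximation bounds for small-set vertex expansion. arXiv:2311.17001, 2023.

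\bibitem[KVV04]{KVV04}
R.~Kannan, S.~Vempala, and A.~Vetta. On clusterings: good, bad and spectral. {\em J. ACM}, 51(3), 2004.

\bibitem[Lee17]{Lee17}
E.~Lee. Partitioning a graph into small pieces with applications to path transversal. In {\em SODA}, 2017. arXiv:1607.05122.

\bibitem[LLR95]{LLR95}
N.~Linial, E.~London, and Y.~Rabinovich. The geometry of graphs and some of its algorithmic applications. {\em Combinatorica}, 15(2), 1995.

\bibitem[LM14]{LM14}
A.~Louis and Y.~Makarychev. Approximation algorithms for hypergraph small set expansion and small set vertex expansion. arXiv:1404.4575, 2014.

\bibitem[LR99]{LR99}
T.~Leighton and S.~Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. {\em J. ACM}, 46(6), 1999.

\bibitem[LR04]{LR04}
K.~Lang and S.~Rao. A flow-based method for improving the expansion or conductance of graph cuts. In {\em IPCO}, 2004.

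\bibitem[PAY23]{PAY23}
P.~A. Papp, G.~Anegg, and A.~N. Yzelman. Partitioning hypergraphs is hard: models, inapproximability, and applications. In {\em SPAA}, 2023. arXiv:2208.08257.

\bibitem[R\"ac08]{Rac08}
H.~R\"acke. Optimal hierarchical decompositions for congestion minimization in networks. In {\em STOC}, 2008.

\bibitem[Ros73]{Ros73}
R.~W. Rosenthal. A class of games possessing pure-strategy Nash equilibria. {\em Int. J. Game Theory}, 2, 1973.

\bibitem[RSS18]{RSS18}
H.~R\"acke, R.~Schwartz, and R.~Stotz. Trees for vertex cuts, hypergraph cuts and minimum hypergraph bisection. In {\em SPAA}, 2018.

\end{thebibliography}
}

\appendix

\section{Matching lower bounds}\label{app:hard}

The reductions below are variants of known ones~\cite{Lee17,RSS18,PAY23}. We include them to confirm that the instance size stays linear in $m$.

\begin{prop}
Under Hypothesis~\ref{hyp}, for every $\eps>0$ there is no polynomial-time $O(n^{1/4-\eps})$-approximation for \SSVE. There is none for \BHP with $b=\lfloor(1+\gamma)n/p\rfloor$, for fixed $p\ge2$ and $0<\gamma<p-1$. There is also no polynomial-time $O(k^{1/4-\eps})$-approximation for \kVS, even for $k=n/2$.
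\end{prop}
\begin{proof}
Take an \MkU instance that asks for $\ell$ out of $m$ sets, each of size at most $r$. We may assume that there are at most $rm$ elements. For the two graph problems, form a clique $K$ containing the elements and some dummy vertices. Add one vertex for each set, adjacent to the elements of that set.

\emph{Expansion.} Let $|K|=(r+1)m$ and $k=\ell$. A set $X$ of size at most $k$ that meets $K$ has $|\partial X|\ge rm\ge r|X|$, which is no better than a single set-vertex. So a $g$-approximation yields $t\le\ell$ sets whose union has size at most $g\cdot\OPT\cdot t/\ell$. Repeating with the remaining sets and the remaining target gives an $O(g\log m)$-approximation for \MkU.

\emph{Separators.} Let $|K|=rm$ and $k=|K|+m-\ell$. Deleting an optimal union isolates $\ell$ set-vertices, so it is feasible. Conversely, let $D$ be a feasible separator. The vertices of $K\setminus D$ and their surviving neighbors are connected, so at least $\ell-|D|$ sets are contained in $D$. Adding at most $|D|$ arbitrary sets gives $\ell$ sets with a union of size at most $(r+1)|D|$. Finally, add isolated vertices to make $n=2k$.

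\emph{Partitions.} Choose $n=O(m)$ large enough that $m<b\le n-m$ and $pb\ge n$. Use a set $K$ of $b-m+\ell$ vertices, one vertex for each set, and isolated vertices up to a total of $n$. Each element gives a hyperedge consisting of $K$ and the sets that contain it. A partition that splits $K$ cuts every hyperedge. Any other feasible partition separates at least $\ell$ sets from $K$, and pays at least the size of their union. Conversely, put $K$ in one part together with all sets except $\ell$ optimal ones, and distribute the rest among the other parts. This costs exactly $\OPT$.
\end{proof}

\end{document}
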